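\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\subhead}[1]{\medskip\refstepcounter{theorem}\noindent{\bf\thetheorem\ #1}}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\hg}{\hat{\mathfrak g}}
\newcommand{\hh}{\hat{\mathfrak h}}
\newcommand{\hn}{\hat{\mathfrak n}}
\newcommand{\hr}{\hat{\mathfrak r}}
\newcommand{\hu}{\hat{\mathfrak u}}
\newcommand{\bc}{\mathbb C}
\newcommand{\bz}{\mathbb Z}
\newcommand{\ca}{\mathcal A}
\newcommand{\cf}{\mathcal F}
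\newcommand{\cw}{\mathcal W}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Asc}{Asc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The Cachazo-Douglas-Seiberg-Witten Conjecture for Symmetric Spaces and Automorphisms of Finite Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\fg$ be a complex simple Lie algebra with dual Coxeter number $h_\fg$, and let $\ip{\ ,\ }$ be the invariant form on $\fg$ for which the long roots have square length 2. Let $\sigma$ be an automorphism of $\fg$ of finite order $m\geq1$. For $j\in\bz$, write $\fg_j$ for its eigenspace with eigenvalue $e^{2\pi ij/m}$, and put
\[
\fk:=\fg_0,\qquad \fp_1:=\fg_{-1},\qquad \fp_2:=\fg_1 .
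\]
The form puts $\fp_1$ and $\fp_2$ in duality; let $\{x_a\}\subset\fp_1$ and $\{y_a\}\subset\fp_2$ be dual bases. The exterior algebra $R:=\wedge(\fp_1\oplus\fp_2)$ of the external direct sum is bigraded, and it contains the three $\fk$-submodules
\begin{align*}
C_1&:=\Bigl\{\sum_a[z,y_a]\wedge x_a: z\in\fg_{-2}\Bigr\}\subset\wedge^2(\fp_1),\\
C_2&:=\Bigl\{\sum_a[z,x_a]\wedge y_a: z\in\fg_{2}\Bigr\}\subset\wedge^2(\fp_2),\\
C_3&:=\Bigl\{\sum_a[z,x_a]\otimes y_a: z\in\fk\Bigr\}\subset\fp_1\otimes\fp_2 .
\end{align*}
Set
\[
A:=R/\ip{C_1\oplus C_2\oplus C_3},\qquad S:=\sum_a x_a\otimes y_a\in(A^{1,1})^\fk .
\]

{\it In this paper we determine the algebra of invariants $A^\fk$ for every $\fg$ and every $\sigma$.}

For $m=1$ we have $\fk=\fp_1=\fp_2=\fg$. This is the {\it diagonal case}, in which $A^\fk$ is the classical chiral ring of supersymmetric Yang-Mills theory. It is the subject of the following conjecture of Cachazo, Douglas, Seiberg and Witten.

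\begin{conjecture}[{[CDSW]}]\label{cdsw}
If $m=1$, then $A^\fg=\bc[S]/\ip{S^{h_\fg}}$.
\end{conjecture}

The classical types were treated in [CDSW], by Witten [W] and by Etingof [E], and type $G_2$ by Etingof-Kac [EK]. Kumar [K2] showed by a uniform topological argument that $S$ generates $A^\fg$. Cederwall-Ferretti [CF] settled the exceptional types, and so completed a type-by-type proof of the conjecture.

For $m=2$, both $\fp_1$ and $\fp_2$ are copies of the $-1$ eigenspace $\fp$, and $A$ is the algebra which Kumar [K3] attached to the symmetric pair $(\fg,\fk)$. Assuming that the $\fk$-module $\fp$ is irreducible, he proved that $S$ generates $A^\fk$. He conjectured that $S^h=0$ and $S^{h-1}\neq0$ for $h=h_\fg-h_\fk$ ([K3, Conjecture 1.3]; we refer throughout to the arXiv version). As far as we know, the order of nilpotency of $S$ for symmetric pairs has remained open.

To state our results, let $\hg$ be the affine Kac-Moody algebra associated to $(\fg,\sigma)$, with its $\bz$-grading, simple roots $\al_k$ and Weyl group $\cw$ (cf.\ \ref{affine}). Define
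\begin{equation}\label{defN}
N:=\min\{\ell(w): w\in\cw\text{ and }\deg(w\al_k)\geq2\text{ for some }k\}.
\end{equation}
Our main result is the following (cf.\ Theorem \ref{main}).

\begin{theorem}\label{intro1}
For every automorphism $\sigma$ of finite order of a simple Lie algebra $\fg$,
\[
A^\fk=\bc[S]/\ip{S^{N+1}} .
\]
\end{theorem}

For $m\leq2$ the integer $N$ has a closed form. A simple ideal of $\fk$ has {\it (Dynkin) index} $j$ if its long roots have square length $2/j$ for the form $\ip{\ ,\ }$. When $m=2$, we define $h_\fk$ to be the largest dual Coxeter number of a simple ideal of $\fk$ of index 1, and we put $h_\fk:=1$ if there is no such ideal. We then obtain the following (cf.\ Theorem \ref{value}).

\begin{theorem}\label{intro2}
{\rm(a)} If $m=1$, then $A^\fg=\bc[S]/\ip{S^{h_\fg}}$.

{\rm(b)} Let $\sigma$ be any involution, with $\fp$ irreducible or not. Then $S$ generates $A^\fk$, and
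\[
S^{h_\fg-h_\fk}\neq0,\qquad S^{h_\fg-h_\fk+1}=0 .
\]
\end{theorem}

Part (a) is Conjecture \ref{cdsw}, here proved by one argument for all types. Part (b) settles Kumar's conjecture, which needs two corrections. First, the exponents must be raised by one: for $(so_{n+1},so_n)$ with $n\geq5$ we have $h_\fg-h_\fk=1$, whereas $S\neq0$. Second, only the ideals of index 1 may be counted in $h_\fk$: for $(sl_n,so_n)$ the last nonzero power is $S^{n-1}$. The values for all symmetric pairs are listed at the end of Section 5, where we also extend the result to semisimple $\fg$. As a by-product, we disprove [K2, Conjecture 3.1] (cf.\ Remark \ref{remarks}).

As in [EK], [K2] and [K3], we start from the description of $\wedge(\fp_1)/\ip{C_1}$ by the minuscule elements of $\cw$. It shows that an invariant linear form on $A$ is a function on the minuscule elements, subject to one system of linear equations for each minuscule $w$. The main step is to solve this system. For $w=1$ it amounts to expanding the central element of $\hg$ in the simple coroots. In Section 3 we carry this expansion along a reduced expression of $w$ by means of embeddings of Verma modules. The rank one operators used there are a variant of the dynamical Weyl group of Tarasov-Varchenko [TV] and Etingof-Varchenko [EV], and the induction is modelled on Demazure's proof of Bott's theorem [D]. In Section 4 we show that the solutions for the various $w$ fit together exactly up to length $N$. That the coefficients of the central element should govern the problem was suggested by the dual graded graphs of Lam-Shimozono [LS].

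Section 5 evaluates $N$. That computation is close to the work of Cellini, M\"oseneder Frajria, Papi and Pasquali [CFPP] on the walls of the polytope of minuscule elements, where such differences of dual Coxeter numbers already occur; see also Papi's lecture [P], which considers that work together with Kumar's conjecture.

Our proofs do not use the results of [K2], [K3] or [CF]. The classification of involutions is used only at the last step of the proof of Theorem \ref{value}(b) and in the table.

\section{Preliminaries and Notation}

\subhead{The affine Lie algebra.}\label{affine}
Let
\[
\hg':=\bigoplus_{j\in\bz}\fg_j\otimes t^j\oplus\bc c,\qquad \hg:=\hg'\oplus\bc d,
\]
where $c$ is central, $[d,x\otimes t^j]=jx\otimes t^j$, and
\[
[x\otimes t^i,y\otimes t^j]=[x,y]\otimes t^{i+j}+i\,\delta_{i,-j}\ip{x,y}c .
\]
The invariant form on $\hg$ is given by $\ip{x\otimes t^i,y\otimes t^j}=\delta_{i,-j}\ip{x,y}$ and $\ip{c,d}=1$, the other pairings being zero. {\it Degree} means the eigenvalue of $d$. We identify $\fp_1$ and $\fp_2$ with the components of $\hg$ of degrees $-1$ and $1$. The component of degree 0 is $\hr:=\fk\oplus\bc c\oplus\bc d$, and $\hu^\pm$ denotes the sum of the components of positive (resp.\ negative) degree.

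Fix a Cartan subalgebra $\fh$ of $\fk$, and put $\fh':=\fh\oplus\bc c$ and $\hh:=\fh'\oplus\bc d$. Let $(\ ,\ )$ be the induced form on $\hh^*$. Let $\delta:=\ip{c,\cdot}$; thus $\delta(d)=1$ and $\delta$ vanishes on $\fk\oplus\bc c$. We use the following facts from [Ka, \S\S6.1--6.3, 8.3--8.7 and Theorem 11.7]. (If $\hg$ has type $X^{(r)}$, the basic imaginary root of [Ka] is $(m/r)\delta$, and the form used there on $\hh^*$ is $r$ times ours.)

\begin{enumerate}
\item[(A1)] The algebra $\hg$ is an affine Kac-Moody algebra with Cartan subalgebra $\hh$. Its simple roots $\al_i$ can be chosen with $\deg\al_i:=\al_i(d)\geq0$, and those of degree 0 are then simple roots for $\fk$. The simple coroots $\al_i^\vee$ form a basis of $\fh'$, and all the coordinates of $c$ in this basis are positive.

\item[(A2)] The form is positive semidefinite on the real span of the roots, with radical $\mathbb R\delta$. The imaginary roots are multiples of $\delta$, and $m\delta$ is one of them. The set of real roots is stable under translation by $\pm m\delta$. If $\rho\in\hh^*$ satisfies $\rho(\al_i^\vee)=1$ for all $i$, then $(\rho,m\delta)=h_\fg$.

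\item[(A3)] A real root $\beta$ has either $|\beta|^2=2$, in which case we call it {\it long}, or $|\beta|^2\leq1$. Some simple root is long. If $\beta$ is long and $\beta+j\delta$ is a root, then $m$ divides $j$.

\item[(A4)] Let $e_i,f_i$ be the Chevalley generators, and let $\omega$ be the linear anti-involution of $\hg$ which exchanges $e_i$ with $f_i$ and fixes $\hh$ pointwise. The symmetric form $\ip{\omega x,x'}$ is positive definite on the real Lie algebra generated by the $f_i$.
\end{enumerate}

We write $\hat\Delta^\pm$ for the sets of positive and negative roots, $\hn^-$ for the sum of the negative root spaces, $\fn^-:=\hn^-\cap\fk$, and $e_\beta$ for a root vector of a real root $\beta$.

\subhead{Minuscule elements.}
For $w\in\cw$ put
\[
\Phi(w):=\hat\Delta^+\cap w\hat\Delta^-,\qquad \lam_w:=w\rho-\rho=-\sum_{\gamma\in\Phi(w)}\gamma .
\]
An index $k$ is an {\it ascent} of $w$ if $w\al_k$ is positive. In that case $\Phi(ws_k)=\Phi(w)\sqcup\{w\al_k\}$. The set of ascents is denoted by $\Asc(w)$, and the {\it degree} of an ascent $k$ is $\deg(w\al_k)$. An ascent of degree at least 2 is called a {\it wall} of $w$. Since real roots of arbitrarily large degree exist, some elements have walls, and $N$ is the least length of such an element.

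As in [CFP], $w$ is called {\it minuscule} if every root in $\Phi(w)$ has degree 1. (Our $w$ is the $w^{-1}$ of [K3].) Let $\Xi$ be the set of minuscule elements and $\Xi_n$ the subset of those of length $n$. For $w\in\Xi$ we write $w\to w'$ if $w'=ws_k$ for an ascent $k$ of degree 1. Then $w'\in\Xi$, and every element of $\Xi$ other than 1 is the head of such an arrow.

\begin{lemma}\label{weyl}
{\rm(a)} Let $w,v\in\cw$ and $\beta:=w\rho-v\rho$. If $\beta\in\bc\delta$, then $v=w$. If $\beta$ is a root, then $v=ws_k$ and $\beta=w\al_k$ for some $k$.

{\rm(b)} Suppose that $w_1\to w'$ and $w_2\to w'$ with $w_1\neq w_2$. Then $w'$ is the only element with this property, and there is $w\in\Xi$ with $w\to w_1$ and $w\to w_2$.

{\rm(c)} An element of length $N$ which has a wall is minuscule.
\end{lemma}

\begin{proof}
(a) Put $\gamma=w^{-1}\beta$. From $|w\rho-\beta|^2=|w\rho|^2$ we get $2(\rho,\gamma)=|\gamma|^2$. If $\beta\in\bc\delta$, this forces $\beta=0$ by (A2), so $v=w$. If $\beta$ is a real root, it says that the coroot $\gamma^\vee$ has height 1. Hence $\gamma=\al_k$ for some $k$, and $v\rho=ws_k\rho$.

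(b) The first assertion holds because $\Phi(w')=\Phi(w_1)\cup\Phi(w_2)$. Write $w_1=w's_k$ and $w_2=w's_l$, and let $s_k\al_l=\al_l+q\al_k$, where $q\geq0$. The roots $-w'\al_k$ and $-w'\al_l$ lie in $\Phi(w')$. Hence so does $-w's_k\al_l$, which has degree $1+q$. Thus $q=0$, so $s_k$ and $s_l$ commute, and $w=w's_ks_l$ is as required.

(c) Every $\gamma\in\Phi(w)$ is of the form $v\al_l$ with $\ell(v)<\ell(w)=N$, so $\deg\gamma\leq1$. If $\deg\gamma=0$, the reflection $s_\gamma$ preserves degrees. Then $s_\gamma w$ is a shorter element with a wall, which is impossible.
\end{proof}

\subhead{The module $\wedge(\fp_1)$.}
Put $\Lambda:=\wedge(\fp_1)$. Let $\eps(x)$ denote exterior multiplication by $x\in\fp_1$, and $\iota(y)$ contraction with $y\in\fp_2$. By (A4), $\fp_1$ and hence $\Lambda$ carry a real structure and a symmetric bilinear form which is positive definite on the real points. From now on $\{x_a\}$ is a real orthonormal basis, so that $y_a=\omega x_a$. The operators
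\[
\eps_a:=\eps(x_a),\qquad \iota_a:=\iota(y_a)
\]
are then real and are transposes of each other.

Let $\ca\subset\Lambda$ be the common kernel of the contractions with the elements of $C_2$, that is, of the operators $\sum_a\iota([z,x_a])\iota_a$ for $z\in\fg_2$. These operators are the transposes of the multiplications by the elements of $C_1$. Hence
\[
\Lambda=\ca\oplus\ca^\perp,\qquad \ca^\perp=\ip{C_1}.
\]
The contractions $\iota(y)$ preserve $\ca$, and the multiplications $\eps(x)$ preserve $\ca^\perp$.

The operator attached to $z\in\fg_2$ sends $x\wedge x'$ to $2\ip{z,[x,x']}$. It follows that $\ca\cap\Lambda^n$ is the space of cycles of degree $-n$ in $\wedge^n(\hu^-)$. There are no $(n+1)$-chains of degree $-n$, so this is the part of degree $-n$ of the homology $H_n(\hu^-)$. We recall the theorem of Garland-Lepowsky.

\begin{theorem}[{[GL]; [K1, Theorem 3.2.7]}]
As an $\hr$-module, $H_n(\hu^-)$ is the direct sum of the irreducible modules with highest weights $\lam_w$, where $w$ runs over the elements of length $n$ such that all the roots in $\Phi(w)$ have positive degree. The highest weight vectors are the classes of $\xi_w:=\bigwedge_{\gamma\in\Phi(w)}e_{-\gamma}$.
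\end{theorem}

The summand indexed by $w$ has degree $-\ell(w)$ exactly when $w$ is minuscule. Therefore
\[
\ca=\bigoplus_{w\in\Xi}V_w,
\]
where $V_w\subset\Lambda^{\ell(w)}$ is the irreducible module generated by $\xi_w$. This decomposition is due to Kostant [Ko] for $m=1$ and to Han for $m=2$ (cf.\ [K3, Theorem 3.3]). The spaces $V_w$ are defined over $\mathbb R$, and they are mutually orthogonal because their highest weights are distinct. The orthogonal projection $P_w$ of $\Lambda$ onto $V_w$ is thus real, symmetric and $\hr$-equivariant.

\begin{lemma}\label{hom}
Let $w,w'\in\Xi$.

{\rm(a)} If $w\neq w'$, then $V_w$ and $V_{w'}$ are not isomorphic as $\fk$-modules.

{\rm(b)} If $w\neq w'$ and $\ell(w)=\ell(w')$, then $\Hom_\fk(\fk\otimes V_w,V_{w'})=0$.

{\rm(c)} Let $\ell(w')=\ell(w)+1$. The space
\[
\Hom_\fk(\fp_2\otimes V_{w'},V_w)\simeq\Hom_\fk(V_{w'},\fp_1\otimes V_w)
\]
is zero unless $w\to w'$. If $w\to w'$, it is a line, spanned by the map $y\mapsto P_w\iota(y)P_{w'}$.
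\end{lemma}

\begin{proof}
In (a), an isomorphism would give $\lam_w-\lam_{w'}\in\bc\delta$, contrary to Lemma \ref{weyl}(a). For a finite-dimensional $\hr$-module $E$ with a weight basis, the multiplicity of $V_{w'}$ in $E\otimes V_w$ is at most the dimension of the weight space of $E$ of weight $\lam_{w'}-\lam_w$. Taking $E=\fk$ and $E=\fp_1$, and using Lemma \ref{weyl}(a) again, we get (b) and the upper bounds in (c). Finally, if $w'=ws_k$ and $\beta=w\al_k$, then $\iota(e_\beta)\xi_{w'}$ is a nonzero multiple of $\xi_w$.
\end{proof}

\section{Verma Modules and the Central Element}

For a $\hg$-module $E$, set
\[
H(E):=(E\otimes\hg')/\hn^-(E\otimes\hg').
\]
This is a right exact functor with values in $\hh$-modules. We denote the class of a tensor by square brackets and weight spaces by subscripts. We shall use the following standard fact several times. If $E=U(\fa)\otimes E_0$ is a free module over a Lie algebra $\fa$, and $X$ is any $\fa$-module, then $E_0\otimes X$ maps bijectively onto $(E\otimes X)/\fa(E\otimes X)$.

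For $v\in\cw$, let $M(v)$ be the Verma module with highest weight $\lam_v$ and generator $1_v$. The map $x\mapsto[1_v\otimes x]$ identifies $\hg'_{w\rho-v\rho}$ with $H(M(v))_{\lam_w}$. So Lemma \ref{weyl}(a) gives
\begin{equation}\label{three}
H(M(v))_{\lam_w}=
\begin{cases}
\fh'&\text{if }v=w,\\
\bc\,[1_v\otimes e_{w\al_k}]\neq0&\text{if }v=ws_k,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
A homomorphism $\phi_k:M(ws_k)\to M(w)$ thus determines a subspace
\[
L_k:=\phi_k\bigl(H(M(ws_k))_{\lam_w}\bigr)\subset\fh'
\]
of dimension at most one. The result of this section holds for all elements of $\cw$, minuscule or not.

\begin{theorem}\label{verma}
For every $w\in\cw$ there are homomorphisms $\phi_k:M(ws_k)\to M(w)$, for $k\in\Asc(w)$, such that the $L_k$ are linearly independent lines in $\fh'$ and
\[
c=\sum_{k\in\Asc(w)}c_k\qquad\text{with }0\neq c_k\in L_k\text{ for every }k.
\]
\end{theorem}

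We begin with a remark on the simplest embeddings. If $\ell(s_jv)>\ell(v)$, then $p(v):=(v\rho)(\al_j^\vee)$ is a positive integer. We regard $M(s_jv)$ as the submodule of $M(v)$ generated by $1_{s_jv}=f_j^{p(v)}1_v$. The operator $f_j$ is locally nilpotent on $M(v)/M(s_jv)$.

Now let $\ell(s_jw)>\ell(w)$. We have $s_jw=ws_l$ if and only if $\al_j=w\al_l$. In this case $p(w)=1$, every homomorphism $\phi_l$ is a multiple of the inclusion, and $[f_j1_w\otimes e_j]=[1_w\otimes\al_j^\vee]$. By (\ref{three}), it follows that
\begin{equation}\label{simple}
\operatorname{Im}\bigl(H(M(s_jw))_{\lam_w}\to\fh'\bigr)=
\begin{cases}
\bc\al_j^\vee&\text{if }\al_j=w\al_l\text{ for some }l,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
In the first case this image equals $L_l$, provided that $\phi_l\neq0$.

\begin{proof}[Proof of Theorem \ref{verma}]
We use induction on $\ell(w)$. For $w=1$, the inclusions give $L_k=\bc\al_k^\vee$, and the assertion is (A1). Assume the theorem for $w$, and let $w'=s_jw$ have length $\ell(w)+1$. Put $f:=f_j$ and $p:=p(w)$. Then $\lam_w(\al_j^\vee)=p-1\geq0$ and $\lam_{w'}=\lam_w-p\al_j$.

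\smallskip
{\it Step 1. Rank one operators.}
Let $\fs\simeq sl_2$ be spanned by $e_j,\al_j^\vee,f$. Let $\hn^-_j$ be the sum of the negative root spaces other than $\bc f$; it is a subalgebra normalized by $\fs+\hh$. For $v\in\cw$, consider the $(\fs+\hh)$-module
\[
X(v):=(M(v)\otimes\hg')/\hn_j^-(M(v)\otimes\hg')\simeq\bc[f]1_v\otimes\hg' .
\]
The operator $f$ is injective on $X(v)$, and $X(v)/fX(v)=H(M(v))$. If $\ell(s_jv)>\ell(v)$, then $X(s_jv)=f^{p(v)}\bc[f]1_v\otimes\hg'$ is a submodule of $X(v)$. The quotient $Z(v):=X(v)/X(s_jv)$ is a sum of finite-dimensional $\fs$-modules.

For such $v$ we define a linear map
\[
B_v:H(M(v))_{\lam_w}\longrightarrow H(M(s_jv))_{\lam_{w'}} .
\]
Given a class $\zeta$, its image in $Z(v)/fZ(v)$ has a unique representative $z\in Z(v)_{\lam_w}$ with $e_jz=0$, because $p-1\geq0$. Lift $z$ to $\tilde z\in X(v)_{\lam_w}$. Since $f^pz=0$, we have $f^p\tilde z\in X(s_jv)$. Let $B_v\zeta$ be the class of $f^p\tilde z$ modulo $fX(s_jv)$. As $p\geq1$, it does not depend on the lift.

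If $B_v\zeta=0$, the injectivity of $f$ gives $f^{p-1}\tilde z\in X(s_jv)$. So $f^{p-1}z=0$, and hence $z=0$. Conversely, $z=0$ implies $B_v\zeta=0$. Therefore
\begin{equation}\label{kernel}
\Ker B_v=\operatorname{Im}\bigl(H(M(s_jv))_{\lam_w}\to H(M(v))_{\lam_w}\bigr).
\end{equation}

\smallskip
{\it Step 2. The operator $B_w:\fh'\to\fh'$.}
The vector $1_w\otimes c$ is killed by $e_j$, and $f^p(1_w\otimes c)=1_{w'}\otimes c$. Hence $B_wc=c$.

Since $w^{-1}\al_j$ is positive, $\Asc(w')$ consists of those $k\in\Asc(w)$ for which $w\al_k\neq\al_j$. By (\ref{simple}) and (\ref{kernel}), there are two possibilities. Either $\Asc(w')=\Asc(w)$ and $B_w$ is injective, or $\Asc(w')=\Asc(w)\setminus\{l\}$ and $\Ker B_w=L_l$. In both cases the spaces $B_wL_k$, for $k\in\Asc(w')$, are linearly independent lines, and
\[
c=\sum_{k\in\Asc(w')}B_wc_k
\]
with all terms nonzero.

\smallskip
{\it Step 3. The homomorphisms for $w'$.}
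Let $k\in\Asc(w')$ and $v:=ws_k$. Then $s_jv=w's_k$ has length $\ell(w)+2$. The image of $\phi_k(1_v)$ in $M(w)/M(w')$ is killed by $e_j$ and has weight $p(v)-1$ under $\al_j^\vee$. Since $f$ is locally nilpotent on this quotient, the image is killed by $f^{p(v)}$. Thus $\phi_k$ restricts to a homomorphism $\phi'_k:M(w's_k)\to M(w')$.

The map $X(v)\to X(w)$ induced by $\phi_k$ is $(\fs+\hh)$-linear and carries $X(s_jv)$ into $X(w')$. So the definition of the operators gives
\[
B_w\circ\phi_k=\phi'_k\circ B_v .
\]
By (\ref{three}), the source and the target of $B_v$ are lines, while $H(M(s_jv))_{\lam_w}=0$. By (\ref{kernel}), $B_v$ is therefore bijective. Hence the subspace of $\fh'$ determined by $\phi_k'$ is $B_wL_k$, and Step 2 completes the induction.
\end{proof}

\section{Structure of the Algebra $A^\fk$}

\subhead{Invariant linear forms on $A$.}\label{forms}
We identify $R^{p,q}=\Lambda^p\otimes(\Lambda^q)^*$ with $\Hom(\Lambda^q,\Lambda^p)$. Multiplication by $x\in\fp_1$ becomes $F\mapsto\eps(x)F$, and multiplication by $y\in\fp_2$ becomes $F\mapsto(-1)^pF\iota(y)$. Every linear form on $R^{p,q}$ is $F\mapsto\tr(TF)$ for a unique $T\in\Hom(\Lambda^p,\Lambda^q)$.

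This form vanishes on the ideal generated by $C_1$ if and only if $T$ kills $\ca^\perp$. It vanishes on the ideal generated by $C_2$ if and only if $T$ takes values in $\ca$. By Lemma \ref{hom}(a), the $\fk$-invariant $T$ with these two properties are the linear combinations of the $P_w$. Since $R$ is a completely reducible $\fk$-module, we see in particular that $(A^{p,q})^\fk=0$ for $p\neq q$.

For $z\in\fk\oplus\bc d$, put
\[
\Gamma_z(T):=\sum_a\iota_a\,T\,\eps([x_a,z]).
\]
Note that $[x_a,d]=x_a$. By the cyclicity of the trace, $\Gamma_d(T)$ represents, up to sign, the form $T$ composed with multiplication by $S$. In the same way, for $z\in\fk$, the operator $\Gamma_z(T)$ represents, up to sign, the form $T$ composed with multiplication by the element of $C_3$ attached to $z$. Consequently the dual of $(A^{n,n})^\fk$ is
\[
\cf_n:=\Bigl\{T=\sum_{w\in\Xi_n}\mu(w)P_w:\ \Gamma_z(T)=0\text{ for all }z\in\fk\Bigr\},
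\]
and $\pm\Gamma_d:\cf_n\to\cf_{n-1}$ is the transpose of multiplication by $S$.

For $w'\in\Xi$, the operator $\Gamma_z(P_{w'})$ kills $\ca^\perp$, takes values in $\ca$, and depends $\fk$-equivariantly on $z$. Lemma \ref{hom} therefore gives
\begin{equation}\label{blocks}
\Gamma_z(P_{w'})=\sum_{w:\,w\to w'}\tau_{w,w'}(z),\qquad \tau_{w,w'}(z):=P_w\Gamma_z(P_{w'})P_w .
\end{equation}
By Schur's lemma, $\tau_{w,w'}(d)=\nu(w,w')P_w$ for a scalar $\nu(w,w')$. This scalar is positive, because $\nu(w,w')\dim V_w$ is the sum of the squares of the entries of the real matrices $P_w\iota_aP_{w'}$, which are not all zero.

For fixed $w$, the maps $\tau_{w,w'}$ belong to the space
\[
E_w:=\Hom_\fk(\fk\oplus\bc d,\End V_w).
\]
So does the map $\kappa_w:z\mapsto\delta(z)P_w$.

\begin{theorem}\label{local}
Let $w\in\Xi$. The elements $\tau_{w,w'}\in E_w$, for $w\to w'$, are linearly independent. Their span contains $\kappa_w$ if and only if $w$ has no wall. In that case
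\[
\kappa_w=\sum_{w':\,w\to w'}r(w,w')\,\tau_{w,w'},
\]
and all the coefficients $r(w,w')$ are nonzero.
\end{theorem}

\begin{proof}
Let $\hu^+$ act trivially on $V_w$, and consider the generalized Verma module
\[
\widetilde V:=U(\hg)\otimes_{U(\hr+\hu^+)}V_w .
\]
It is free over $U(\hu^-)$, so
\[
H(\widetilde V)_{\lam_w}=\Bigl(\bigl(V_w\otimes(\fk\oplus\bc c)\bigr)\big/\fn^-\bigl(V_w\otimes(\fk\oplus\bc c)\bigr)\Bigr)_{\lam_w}.
\]
In a completely reducible $\fk$-module, the highest weight vectors map bijectively onto the $\fn^-$-coinvariants. Thus $\psi\mapsto[\psi(\xi_w)]$ identifies $\Hom_\fk(V_w,V_w\otimes(\fk\oplus\bc c))$ with $H(\widetilde V)_{\lam_w}$. The invariant form puts $\fk\oplus\bc c$ and $\fk\oplus\bc d$ in duality, and we obtain an identification
\[
H(\widetilde V)_{\lam_w}=E_w,\qquad\text{under which }[\xi_w\otimes c]=\kappa_w .
\]

The surjection $M(w)\to\widetilde V$ with $1_w\mapsto\xi_w$ induces a surjection $\pi:\fh'\to E_w$, and $\pi(c)=\kappa_w$. Choose the $\phi_k$ as in Theorem \ref{verma}. We prove the following two assertions.

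\smallskip
(i) {\it The kernel of $\pi$ is the sum of the lines $L_k$ with $\deg(w\al_k)=0$.}

By the usual presentation of the finite-dimensional module $V_w$, the kernel of $M(w)\to\widetilde V$ is the sum of the submodules $M(s_jw)$ with $\deg\al_j=0$. By right exactness and (\ref{simple}), $\Ker\pi$ is the sum of those $L_k$ for which $w\al_k$ is a simple root of degree 0. Now let $k$ be any ascent of degree 0. Then $w\al_k$ is a positive root of $\fk$, and $w\rho$ takes the value 1 on its coroot. Since $w\rho$ is a positive integer on every simple coroot of $\fk$, the root $w\al_k$ is simple. This proves (i).

It follows from (i) and Theorem \ref{verma} that the spaces $\pi(L_k)$, for the ascents of positive degree, are linearly independent lines. Moreover, $\kappa_w$ lies in their sum and has a nonzero component in each of them.

\smallskip
(ii) {\it If $\beta=w\al_k$ has degree 1 and $w'=ws_k$, then $\pi(L_k)=\bc\,\tau_{w,w'}$.}

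The image of $\phi_k(1_{w'})$ in $\widetilde V$ lies in the component of degree $-\ell(w)-1$, which is $\fp_1\otimes V_w$. It is a highest weight vector for $\fk$, of weight $\lam_{w'}$, and it is nonzero because $\pi(L_k)\neq0$. By Lemma \ref{hom}(c), it is a nonzero multiple of $\sum_ax_a\cdot P_w\iota_a\xi_{w'}$. Define $\fk$-module maps
\[
V_w\overset{G}{\longrightarrow}V_{w'}\otimes\fp_2\overset{F}{\longrightarrow}V_w\otimes(\fk\oplus\bc c)
\]
by
\[
G(\xi)=\sum_bP_{w'}\eps_b\xi\otimes y_b,\qquad F(\xi'\otimes y)=\sum_aP_w\iota_a\xi'\otimes[x_a,y],
\]
the bracket being taken in $\hg$. As $x_a\in\hn^-$, we have
\[
\Bigl[\sum_ax_a\cdot P_w\iota_a\xi_{w'}\otimes e_\beta\Bigr]=-[F(\xi_{w'}\otimes e_\beta)]
\]
in $H(\widetilde V)$. So $[F(\xi_{w'}\otimes e_\beta)]$ spans $\pi(L_k)$.

The map $G$ is nonzero by Lemma \ref{hom}(c). Hence $G(\xi_w)$ is a nonzero highest weight vector, and its class in the $\fn^-$-coinvariants of $V_{w'}\otimes\fp_2$ is nonzero. Since $V_{w'}=U(\fn^-)\xi_{w'}$, the weight $\lam_w$ part of these coinvariants is spanned by the class of $\xi_{w'}\otimes e_\beta$. Therefore $\pi(L_k)$ is spanned by $[FG(\xi_w)]$. The corresponding element of $E_w$ is
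\[
z\mapsto\sum_{a,b}\ip{z,[x_a,y_b]}\,P_w\iota_aP_{w'}\eps_bP_w
=\sum_aP_w\iota_aP_{w'}\eps([z,x_a])P_w=-\tau_{w,w'}(z).
\]
This proves (ii).

\smallskip
The ascents of positive degree are those of degree 1, which correspond to the arrows $w\to w'$, together with the walls. The theorem follows.
\end{proof}

We next compare the coefficients $r(w,w')$ for different $w$.

\begin{lemma}\label{square}
Let $w\to w_1\to w'$ and $w\to w_2\to w'$ with $w_1\neq w_2$. If none of $w,w_1,w_2$ has a wall, then
\[
r(w,w_1)\,r(w_1,w')=r(w,w_2)\,r(w_2,w').
\]
\end{lemma}

\begin{proof}
Put $T:=\sum_{v:\,w_1\to v}r(w_1,v)P_v$. By (\ref{blocks}) and Theorem \ref{local},
\[
P_{w_1}\Gamma_z(T)=\delta(z)P_{w_1}.
\]
For $y\in\fp_2$, consider the operator
\[
Y(y):=\sum_aP_w\,\iota_a\,P_{w_1}\,\iota(y)\,T\,\eps_a:\ \Lambda^{\ell(w)+1}\to V_w .
\]
It kills $\ca^\perp$ and is $\fk$-equivariant in $y$. By Lemma \ref{hom}(c), there are scalars $q(u)$ such that
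\[
Y(y)=\sum_{u:\,w\to u}q(u)\,P_w\iota(y)P_u .
\]
We compute $\sum_bY(y_b)\,\eps([x_b,z])P_w$ from both expressions for $Y$. Since $\eps_a$ anticommutes with $\eps([x_b,z])$, we find
\[
\sum_uq(u)\,\tau_{w,u}(z)=-\sum_aP_w\iota_aP_{w_1}\Gamma_z(T)\,\eps_aP_w=-\nu(w,w_1)\,\kappa_w(z).
\]
Hence $q(u)=-\nu(w,w_1)\,r(w,u)$, by Theorem \ref{local}.

By Lemma \ref{weyl}(b), $w'$ is the only element $v$ with $w_1\to v$ and $w_2\to v$. So, by Lemma \ref{hom}(c),
\[
Y(y)P_{w_2}=r(w_1,w')\sum_aP_w\iota_aP_{w_1}\iota(y)P_{w'}\eps_aP_{w_2}.
\]
The left side equals $q(w_2)P_w\iota(y)P_{w_2}$. Take $y=y_b$, multiply on the right by $\eps_bP_w$, sum over $b$ and take the trace. This gives
\begin{equation}\label{tetra}
r(w_1,w')\,D=-\nu(w,w_1)\,\nu(w,w_2)\,r(w,w_2)\dim V_w,
\end{equation}
where
\[
D:=\sum_{a,b}\tr\bigl(P_w\,\iota_a\,P_{w_1}\,\iota_b\,P_{w'}\,\eps_a\,P_{w_2}\,\eps_b\,P_w\bigr).
\]
The right side of (\ref{tetra}) is nonzero, so $D\neq0$. Transposing the operator under the trace and exchanging $a$ with $b$, we see that $D$ is symmetric in $w_1$ and $w_2$. Comparing (\ref{tetra}) with the identity obtained by exchanging $w_1$ and $w_2$, we get
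\[
r(w_1,w')/r(w,w_2)=r(w_2,w')/r(w,w_1),
\]
as claimed.
\end{proof}

We can now prove the main theorem. Below, $P_w$ is also regarded as an element of $(R^{n,n})^\fk=\End_\fk(\Lambda^n)$, where $n=\ell(w)$.

\begin{theorem}\label{main}
Let $\sigma$ be an automorphism of finite order of a simple Lie algebra $\fg$, and let $N$ be defined by {\rm(\ref{defN})}. Then $S$ generates $A^\fk$, and
\[
S^N\neq0,\qquad S^{N+1}=0 .
\]
Moreover, for $w\in\Xi$, the image of $P_w$ in $A$ is nonzero if and only if $\ell(w)\leq N$.
\end{theorem}

\begin{proof}
Let $n\geq1$ and $T=\sum_{w'\in\Xi_n}\mu(w')P_{w'}\in\cf_n$. Write $\Gamma_d(T)=\sum_{w\in\Xi_{n-1}}\mu^-(w)P_w$. Since $\Gamma_z(T)=\delta(z)\Gamma_d(T)$ for all $z\in\fk\oplus\bc d$, identity (\ref{blocks}) gives
\begin{equation}\label{system}
\sum_{w':\,w\to w'}\mu(w')\,\tau_{w,w'}=\mu^-(w)\,\kappa_w\qquad\text{for all }w\in\Xi_{n-1}.
\end{equation}

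\smallskip
{\it Generation.}
If $\Gamma_d(T)=0$, then (\ref{system}) and the linear independence in Theorem \ref{local} show that all the $\mu(w')$ vanish. So $\Gamma_d:\cf_n\to\cf_{n-1}$ is injective. Dually, multiplication by $S$ maps $(A^{n-1,n-1})^\fk$ onto $(A^{n,n})^\fk$. As there are no invariants in bidegrees $(p,q)$ with $p\neq q$, the element $S$ generates $A^\fk$. In particular $\dim\cf_n\leq1$ for all $n$.

\smallskip
{\it Nonvanishing.}
No element of length less than $N$ has a wall. We define nonzero numbers $\mu_0(w)$, for $w\in\Xi$ with $\ell(w)\leq N$, by
\[
\mu_0(1)=1,\qquad \mu_0(w')=\mu_0(w)\,r(w,w')\quad\text{whenever }w\to w' .
\]
This is consistent, by induction on $\ell(w')$. Indeed, suppose that $w_1\to w'$ and $w_2\to w'$ with $w_1\neq w_2$, and choose $w$ as in Lemma \ref{weyl}(b). The two candidates for $\mu_0(w')$ are $\mu_0(w)r(w,w_i)r(w_i,w')$ for $i=1,2$, and they agree by Lemma \ref{square}.

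For $n\leq N$, put $T_n:=\sum_{w\in\Xi_n}\mu_0(w)P_w$. By (\ref{blocks}) and Theorem \ref{local},
\[
\Gamma_z(T_n)=\delta(z)\,T_{n-1}\qquad(1\leq n\leq N).
\]
Hence $T_n\in\cf_n$, and this form takes the value $\pm1$ on $S^n$. Thus $S^N\neq0$. Its value on $P_w$, for $w\in\Xi_n$, is $\mu_0(w)\dim V_w\neq0$. So the image of $P_w$ in $A$ is nonzero when $\ell(w)\leq N$.

\smallskip
{\it Vanishing.}
Let $T\in\cf_{N+1}$. Since $\cf_N=\bc T_N$, we have $\Gamma_d(T)=\theta\,T_N$ for a scalar $\theta$. By Lemma \ref{weyl}(c), some $w\in\Xi_N$ has a wall. For this $w$, identity (\ref{system}) and Theorem \ref{local} give $\theta\mu_0(w)=0$. So $\theta=0$, and $T=0$ by the injectivity of $\Gamma_d$. Hence $S^{N+1}=0$, and $(A^{n,n})^\fk=0$ for all $n>N$.
\end{proof}

\section{The Value of $N$ for Symmetric Spaces}

Recall the definition of $h_\fk$ from the Introduction. Together with Theorem \ref{main}, the following result proves Theorem \ref{intro2}.

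\begin{theorem}\label{value}
{\rm(a)} If $m=1$, then $N=h_\fg-1$.

{\rm(b)} If $m=2$, then $N=h_\fg-h_\fk$.
\end{theorem}

\begin{proof}
Write $h=h_\fg$.

\smallskip
{\it Upper bounds.}
A positive real root $\beta$ whose coroot has height $q$ is of the form $w\al_k$ with $\ell(w)\leq q-1$. Indeed, unless $\beta$ is simple, some simple reflection keeps it positive and lowers the height of its coroot. If $\beta$ is long, then $q=(\rho,\beta)$.

Let $\al$ be a long simple root; if $m=1$, take the simple root of degree 1, which is long. The coroot of the long positive root $m\delta-\al$ has height $h-1$, and $s_\al(m\delta-\al)=m\delta+\al$ has degree at least 2. Hence $N\leq h-1$.

Now let $m=2$, and let $\fk'$ be a simple ideal of $\fk$ of index 1, with highest root $\theta'$ and dual Coxeter number $h'$. The long root $2\delta-\theta'$ has degree 2, and its coroot has height $h-h'+1$. Hence $N\leq h-h'$. This proves the inequality $\leq$ in both (a) and (b).

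\smallskip
{\it Lower bounds.}
We first note that, for real roots $\gamma$ and $\beta$,
\begin{equation}\label{cs}
(\gamma,\beta)\leq1\qquad\text{if }\gamma-\beta\notin\bc\delta .
\end{equation}
To see this, we may assume that $|\gamma|\geq|\beta|$. By (A2) and the Cauchy-Schwarz inequality, the integer $\beta(\gamma^\vee)$ is less than 2. So $(\gamma,\beta)\leq|\gamma|^2/2\leq1$.

Choose $w$ of length $N$ and $k$ such that $\beta:=w\al_k$ has degree at least 2. By Lemma \ref{weyl}(c), $w$ is minuscule. Consider the real root $\eta:=\beta-m\delta$. Since $(w\rho,\beta)=|\beta|^2/2$ and $|\beta|=|\eta|$, we have
\begin{equation}\label{sum}
\sum_{\gamma\in\Phi(w)}(\gamma,\beta)=(\rho-w\rho,\beta)=h+(\rho,\eta)-|\eta|^2/2 .
\end{equation}
The root $w^{-1}\eta=\al_k-m\delta$ is negative. So either $\eta\in\Phi(w)$, or $\eta$ is negative.

\smallskip
{\it Case I: $\eta\in\Phi(w)$.}
All the roots in $\Phi(w)$ have the same degree, so (\ref{cs}) applies to each of them except $\eta$. Also $(\eta,\beta)\leq2$. The left side of (\ref{sum}) is thus at most $N+1$. The right side is at least $h$, because $\eta$ is positive. Hence $N\geq h-1$, which suffices for both (a) and (b).

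\smallskip
{\it Case II: $\eta$ is negative.}
Then $m=2$, $\deg\beta=2$, and $-\eta$ is a positive root of a simple ideal $\fk'$ of $\fk$. Let $j$, $\theta'$ and $h'$ be the index, the highest root and the dual Coxeter number of $\fk'$.

Every term on the left of (\ref{sum}) is at most 1. This follows from (\ref{cs}) unless $\gamma=\beta-\delta$. In that case $\beta$ is not long, by (A3), and so $(\gamma,\beta)=|\beta|^2\leq1$. Further, $(\rho,-\eta)\leq(\rho,\theta')=(h'-1)/j$ and $|\eta|^2/2\leq1/j$. Therefore
\[
N\geq h-h'/j .
\]
This gives $N\geq h-h_\fk$ if $j=1$ or if $j\geq h'$.

It remains to treat $1<j<h'$. By the classification of involutions ([Ka, \S8.6], [He, Chapter X]), $\fk$ has a simple ideal of index greater than 1 and not isomorphic to $sl_2$ only if $(\fg,\fk)$ is $(sl_n,so_n)$ or $(sp_{2n},gl_n)$. In these two families a Cartan subspace $\fa\subset\fp$ has dimension $n-1$ and $n$ respectively, that is, $h-1$. We now restrict to $\fa$, as Witten [W] did in the diagonal case. The orthogonal projection $\fp\to\fa$ induces an algebra homomorphism $R\to\wedge(\fa\oplus\fa)$. It kills $C_1$, $C_2$ and $C_3$, because $\fa$ is abelian, and it sends $S$ to a nondegenerate bivector. Hence $S^{h-1}\neq0$ in $A$, and $N\geq h-1$ by Theorem \ref{main}.
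\end{proof}

The resulting values of $N$, the exponent of the last nonzero power of $S$, are as follows. Here $p\leq q$ and $\fg$ is simple.
\[
\begin{array}{llc|llc}
\fg&\fk&N&\fg&\fk&N\\ \hline
sl_n&so_n&n-1&E_6&F_4&3\\
sl_{2n}&sp_{2n}&n-1&E_7&sl_8&10\\
sl_{p+q}&s(gl_p\oplus gl_q)&p&E_7&so_{12}\oplus sl_2&8\\
so_{p+q}&so_p\oplus so_q&p&E_7&E_6\oplus\bc&6\\
so_{2n}&gl_n&n-2&E_8&so_{16}&16\\
sp_{2n}&gl_n&n&E_8&E_7\oplus sl_2&12\\
sp_{2p+2q}&sp_{2p}\oplus sp_{2q}&p&F_4&sp_6\oplus sl_2&5\\
E_6&sp_8&7&F_4&so_9&2\\
E_6&sl_6\oplus sl_2&6&G_2&sl_2\oplus sl_2&2\\
E_6&so_{10}\oplus\bc&4&&&
\end{array}
\]

The definition of $A$ makes sense for any involution of a semisimple Lie algebra with a $\sigma$-invariant nondegenerate invariant form. Such a symmetric pair is an orthogonal direct sum of indecomposable ones. A summand on which $\sigma$ is nontrivial is either simple, or of the form $\fs\oplus\fs$ with $\fs$ simple and $\sigma$ exchanging the factors.

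\begin{corollary}
Let $\sigma$ be an involution of a semisimple Lie algebra $\fg$. Let $(\fg^i,\fk^i)$, for $1\leq i\leq n$, be the indecomposable summands of $(\fg,\fk)$ on which $\sigma$ is nontrivial, and let $S_i$ be the corresponding quadratic invariants. Then
\[
A^\fk=\bc[S_1,\dots,S_n]/\ip{S_1^{N_1+1},\dots,S_n^{N_n+1}},
\]
where $N_i=h_{\fg^i}-h_{\fk^i}$ if $\fg^i$ is simple, and $N_i=h_\fs-1$ if $\fg^i=\fs\oplus\fs$.
\end{corollary}

\begin{proof}
The algebra $A$ is the graded tensor product of the algebras of the summands, and $\fk^i$ acts only on the $i$-th factor. The algebra of the summand $\fs\oplus\fs$ is the algebra of $\fs$ with $m=1$. Now apply Theorem \ref{intro2}.
\end{proof}

\begin{remark}\label{remarks}
(a) In [K3, Remark 4.9], the irreducibility of $\fp$ is said to be necessary for $A^\fk$ to be generated by $S$. For simple $\fg$ this is not so. In the Hermitian case the invariants of total degree 2 in $R$ form a space of dimension 4, but the centre of $\fk$ contributes one invariant to each of $C_1$, $C_2$ and $C_3$.

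(b) Let $m=1$. The minuscule elements then correspond to the abelian ideals $I$ of a Borel subalgebra of $\fg$, with $\ell(w)=\dim I$. Under the isomorphism of [K2, Theorem 2.2], the Schubert class attached to $I$ is a nonzero multiple of the class of $P_w$. Conjecture 3.1 of [K2] asserts that this class vanishes in $A$ whenever $I$ contains a root space whose root is orthogonal to the highest root. By Theorems \ref{main} and \ref{value}, it vanishes exactly when $\dim I\geq h_\fg$. So that conjecture fails for $sl_5$. The ideal with roots $\epsilon_i-\epsilon_j$, where $i\in\{1,2\}$ and $j\in\{4,5\}$, has dimension $4<h_\fg$, and its root $\epsilon_2-\epsilon_4$ is orthogonal to $\epsilon_1-\epsilon_5$.
\end{remark}

\begin{thebibliography}{CDSW}
\bibitem[P]{P} P. Papi, Maximal abelian Borel stable subspaces and the CDSW conjecture for symmetric spaces, lecture slides, {\tt degraaf.maths.unitn.it/ssg2/papi.pdf}.
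\end{thebibliography}

\end{document}
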